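\documentclass[a4paper,11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\tr}{Tr}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\cN{\mathcal N}

\begin{document}

\title[Optimal Sobolev--Orlicz inequalities]{Optimal Sobolev--Orlicz
  inequalities\\ from the spectral density}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We sharpen Rumin's Sobolev--Orlicz inequality for positive operators
  of spectral density $F$. Its constant $4$ can be lowered to
  $3.015\ldots$, which is optimal when the density is measured
  pointwise. We then study a scale of inequalities on mixed states,
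  indexed by the order $k$ of a Riesz mean of $F$. They hold for all
  operators if and only if $k\geq 2$, and their Orlicz function is then
  the largest possible one, for every $F$. For the Euclidean Laplacian
  they hold for $k\geq 1$. This improves the constants in the
  Cwikel--Lieb--Rozenblum inequality. In dimension three, Lieb's
  constant $0.1156$ becomes $0.1029$.
\end{abstract}

\keywords{Sobolev--Orlicz inequality, spectral density, mixed states,
  trace inequality, Cwikel--Lieb--Rozenblum inequality}

\subjclass[2020]{46E35, 35P15, 47A63, 58J50.}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

Consider a positive self-adjoint operator $A$ on a separable space
$L^2(X,\mu)$, with $\mu$ $\sigma$-finite. Write
$\E(f)=\|A^{1/2}f\|_2^2$ and $\Pi_\lambda=\chi_A(]0,\lambda])$, and let
$\mathcal D$ be the space of functions of finite energy orthogonal to
$\ker A$. We assume throughout that
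\[
  F(\lambda)=\|\Pi_\lambda\|_{1,\infty}\qquad\text{and}\qquad
  G(\lambda)=\int_{]0,\lambda]}\frac{dF(u)}{u}
\]
are finite, with $F(0^+)=0$. Rumin proved in
\cite[Theorem~1.1]{Rumin09} that every non zero $f\in\mathcal D$
satisfies
\begin{equation}
  \label{eq:rumin}
  \int_X H\Bigl(\frac{|f|^2}{4\E(f)}\Bigr)d\mu\leq 1,
\end{equation}
with $H(y)=y\,G^{-1}(y)$ and
$G^{-1}(y)=\sup\{\lambda\mid G(\lambda)\leq y\}$. No Markov property of
$e^{-tA}$ is needed.

This was extended to mixed states in \cite{Rumin10}, and the method was
refined in \cite{Rumin11}. Frank \cite{Frank} showed that, for
polynomial $F$, the mixed state inequality is dual to a form of the
Cwikel--Lieb--Rozenblum (CLR) bound, and he raised the problem of its
best constant. To our knowledge, the best CLR constants so far are
those of Lieb \cite{Lieb} for the Laplacian in dimensions $3$ and $4$,
and in higher dimensions those of Carvalho Corso and Ried \cite{CR}.
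The latter also cover fractional Laplacians, and are the best that the
method of Hundertmark, Kunstmann, Ried and Vugalter \cite{HKRV} can
give.

\smallskip

Our aim is to find optimal forms of \eqref{eq:rumin}. As in
\cite{Rumin11}, we use the pointwise density
$F_x(\lambda)=\Pi_\lambda(x,x)\leq F(\lambda)$, see
Section~\ref{sec:proofs}. A subscript $x$ on a function built from $F$
means that $F$ is replaced by $F_x$. This can only increase the Orlicz
functions below, so each inequality stays true when the subscript is
dropped. We begin with the function $H$ itself.

\begin{thm}
  \label{thm:pure}
  If $f\in\mathcal D$ has energy $\E(f)=t<1$, then
  \begin{equation}
    \label{eq:pure}
    \int_X H_x(|f(x)|^2)\,d\mu\leq J(t)=\int_0^t\frac{du}{(1-\sqrt u)^2}
    =\frac{2\sqrt t}{1-\sqrt t}+2\ln(1-\sqrt t).
  \end{equation}
  For each $t$, the number $J(t)$ is the supremum of the left side over
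  all $X$, $A$ and $f$.
\end{thm}

Thus the right side of \eqref{eq:rumin} can be lowered to
$J(1/4)=2-2\ln2$. Alternatively, $4$ can be replaced by the root
$c=3.015\ldots$ of $J(1/c)=1$, and with $H_x$ no smaller constant works.

The next result is optimal in a stronger sense, namely for each $F$
separately. We call \emph{state} a finite or countable family $(f_i)$ in
$\mathcal D$ such that the $A^{1/2}f_i$ are pairwise orthogonal. Its
density is $\rho=\sum_i|f_i|^2$. For a real $k\geq0$, set
\begin{gather*}
  G^{(k)}(\lambda)=\int_{]0,\lambda]}\Bigl(1-\frac u\lambda\Bigr)^k\,
  \frac{dF(u)}u,\qquad
  H^{(k)}(y)=\int_0^{+\infty}\bigl(y-G^{(k)}(\lambda)\bigr)_+\,d\lambda,\\
  S_k(t)=\int_0^t\frac{du}{1-u^{1/k}}\quad\text{for }0\leq t<1,
  \qquad\text{with }S_0(t)=t.
\end{gather*}
So $G^{(k)}\leq G^{(0)}=G$, and $H^{(k)}$ is the primitive of the inverse
function of $G^{(k)}$. Also $S_1(t)=-\ln(1-t)$ and
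$S_2(t)=-2\sqrt t-2\ln(1-\sqrt t)$. We say that $A$ satisfies $(I_k)$ if
\begin{equation}
  \tag{$I_k$}
  \int_X H^{(k)}_x(\rho(x))\,d\mu\leq\sum_iS_k(\E(f_i))
\end{equation}
for every state with all $\E(f_i)<1$.

\begin{thm}
  \label{thm:mixed}
  $\bullet$ If $k\geq2$, every operator $A$ satisfies $(I_k)$.

  $\bullet$ If $0\leq k<2$, then $(I_k)$ fails for some invariant
  operator on the group $\Z/2\Z$.

  $\bullet$ Let $k>0$ and let $A$ be translation invariant on $\R^n$, so
  that $F_x=F$. If $(I_k)$ holds with a lower semicontinuous function
  $\widetilde H\geq0$ in place of $H^{(k)}$, then
  $\widetilde H\leq H^{(k)}$. Every spectral density $F$ is that of such
  an operator.
\end{thm}

Hence, for any given $F$ and $k\geq2$, the function $H^{(k)}$ is the
largest Orlicz function for which $(I_k)$ holds on all operators of
density $F$. On the Euclidean space one can cross the threshold $k=2$.

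\begin{thm}
  \label{thm:laplace}
  For $n\geq3$, the operator $-\Delta$ on $\R^n$ satisfies $(I_k)$ for
  all $k\geq1$.
\end{thm}

In that case $F(\lambda)=C_n\lambda^{n/2}$, with
$C_n=(2\pi)^{-n}\mathrm{vol}(B_n)$. Then $H^{(k)}$ is a multiple of
$y^{n/(n-2)}$, and the constant is sharp by Theorem~\ref{thm:mixed}.

\smallskip

To compare these results with the earlier ones, let $\varphi_k(r)=0$ for
$0\leq r\leq1$ and $\varphi_k(r)=\int_1^r(1-1/s)^k\,ds$ for $r\geq1$. In
particular
\[
  \varphi_1(r)=r-1-\ln r,\qquad\varphi_2(r)=r-r^{-1}-2\ln r
  \qquad\text{for }r\geq1.
\]
For $\alpha>1$, with $\mathrm B$ the Beta function, we put
\[
  \kappa_k(\alpha)=\mathrm B(\alpha-1,k+1)\,
  \min_{r>1}\frac{r^\alpha}{\varphi_k(r)}.
\]

\begin{cor}
  \label{cor:poly}
  Suppose that $F(\lambda)\leq C\lambda^\alpha$ with $\alpha>1$, and let
  $\kappa=\kappa_2(\alpha)$.

  $\bullet$ Every state with all $\E(f_i)\leq1$ satisfies
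  \begin{equation}
    \label{eq:sobolev}
    \int_X\rho^{\frac\alpha{\alpha-1}}\,d\mu
    \leq(\kappa C)^{\frac1{\alpha-1}}\sum_i\E(f_i).
  \end{equation}
  In particular
  $\|f\|_{2\alpha/(\alpha-1)}\leq(\kappa C)^{\frac1{2\alpha}}\|A^{1/2}f\|_2$
  on $\mathcal D$.

  $\bullet$ Let $V\geq0$. If $\E(f)<\int_XV|f|^2d\mu$ for all non zero
  $f$ in an $N$-dimensional subspace of $\mathcal D$, then
  \begin{equation}
    \label{eq:clr}
    N\leq\kappa C\int_XV^\alpha\,d\mu.
  \end{equation}

  $\bullet$ For $-\Delta$ on $\R^n$, one can take $\kappa=\kappa_1(n/2)$.
\end{cor}

Here are the values of $\kappa$ in \eqref{eq:clr}. The first line is what
the inequalities of \cite{Rumin09,Rumin10} give, and the last two are
rounded upwards.
\[
  \begin{array}{ll|ccccc}
    &\alpha&3/2&2&5/2&3&\to+\infty\\ \hline
    \text{Rumin}&\text{any }A&24&32&53.33&96&+\infty\\
    \text{Frank}&\text{any }A&11.62&12&12.78&13.5&20.09\\
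    \text{Carvalho Corso--Ried}&(-\Delta)^s&7.52&6.28&5.89&5.70&5.34\\
    \text{Lieb}&-\Delta&6.85&6.03&&&\\ \hline
    \kappa_2(\alpha)&\text{any }A&6.37&5.27&4.93&4.77&4.47\\
    \kappa_1(\alpha)&-\Delta&6.09&4.92&4.52&4.31&3.70
  \end{array}
\]
For instance $-\Delta-V$ on $\R^3$ has at most $0.1029\int V^{3/2}$
negative eigenvalues, where Lieb's constant is $0.1156$.

We do not determine the best constants in \eqref{eq:sobolev} and
\eqref{eq:clr}. For \eqref{eq:clr} on $\R^3$, the value conjectured by
Lieb and Thirring \cite{LT} is $\kappa=8/\sqrt3=4.618\ldots$ We also leave
open whether the Laplacian satisfies $(I_k)$ for some $k<1$, and whether
$J$ remains optimal when $H_x$ is replaced by $H$.

\section{Proofs of the inequalities}
\label{sec:proofs}

The first part of Theorem~\ref{thm:mixed} comes from an inequality on
matrices.

\begin{prop}
  \label{prop:trace}
  Let $V=\sum_iv_iP_i$ and $B=\sum_jb_jQ_j$ be the spectral
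  decompositions of two positive semi-definite matrices. Then for
  $k\geq2$
  \begin{equation}
    \label{eq:trace}
    \tr\varphi_k(B^{1/2}VB^{1/2})\leq\sum_{i,j}\varphi_k(v_ib_j)\tr(P_iQ_j).
  \end{equation}
\end{prop}

This is a multiplicative counterpart of a recent inequality of Kumar and
Meka \cite[Theorem~9]{KM}, who bound $\tr f(Y+Z)$ in the same way for
Hermitian $Y,Z$ when $f''$ is convex. Their case $f(t)=t_+^3$ is the
limit of \eqref{eq:trace} for $k=2$, $V=e^{\varepsilon Y}$,
$B=e^{\varepsilon Z}$ and $\varepsilon\to0$. The fourth order condition
appeared before in Hein\"avaara's comparison of free and classical
convolutions \cite{Heinavaara}.

\begin{proof}
  For $l>k\geq0$, differentiation in $r$ shows that
  \begin{equation}
    \label{eq:AL}
    \varphi_l(r)=\frac1{\mathrm B(k+1,l-k)}
    \int_0^1\varphi_k(ur)\,u^{k-1}(1-u)^{l-k-1}\,du.
  \end{equation}
  So it is enough to treat $k=2$, as in the argument of Aizenman and Lieb
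  \cite{AL}. Adding a small multiple of the identity, we may assume that
  $V$ and $B$ are invertible. We write $A=B^{-1}$ and cut both $V$ and $A$
  at the same level $s>0$:
  \[
    V_s=\min(V,s),\qquad A_s=\min(A,s),\qquad
    T_s=V_s^{1/2}A_s^{-1}V_s^{1/2}.
  \]
  The function $\Phi(s)=\tr\varphi_2(T_s)$ is continuous. It vanishes for
  small $s$, where $T_s=1$, and equals the left side of \eqref{eq:trace}
  for large $s$.

  Suppose that $s$ is not an eigenvalue of $V$ or $A$, and let
  $P=\chi_V(]s,+\infty[)$ and $Q=\chi_A(]s,+\infty[)$. Then
  \[
    \frac{dT_s}{ds}=\frac1{2s}(PT_s+T_sP)-\frac1{s^2}V_s^{1/2}QV_s^{1/2}.
  \]
  The function $\varphi_2$ is $C^1$, and
  $0\leq r\varphi_2'(r)\leq r-2+r^{-1}$ for all $r>0$. Hence
  \[
    \Phi'(s)=\tr\Bigl(\varphi_2'(T_s)\frac{dT_s}{ds}\Bigr)
    \leq\frac1s\tr\bigl(PT_s\varphi_2'(T_s)\bigr)
    \leq\frac1s\tr\bigl(P(T_s-2+T_s^{-1})\bigr).
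  \]
  Since $V_s=s$ on the range of $P$, we have $PT_sP=sPA_s^{-1}P$ and
  $PT_s^{-1}P=s^{-1}PA_sP$. Therefore
  \[
    \Phi'(s)\leq\tr\bigl(PA_s^{-1}(1-A_s/s)^2\bigr)
    =\sum_{v_i>s}\sum_jb_j\,\varphi_2'(sb_j)\tr(P_iQ_j).
  \]
  Integration in $s$ gives \eqref{eq:trace}.
\end{proof}

We now specify the pointwise density. For rational $\lambda$ let
$F_x(\lambda)=\sum_j|\Pi_\lambda e_j(x)|^2$, where $(e_j)$ is a Hilbert
basis. Since $\|\Pi_\lambda\|_{2,\infty}^2=F(\lambda)$, this is at most
$F(\lambda)$ almost everywhere. Its integral over a set $\Omega$ is
$\tr(\chi_\Omega\Pi_\lambda\chi_\Omega)$, so it increases with $\lambda$
for almost every $x$. Taking right limits defines $F_x$ everywhere, and
\begin{equation}
  \label{eq:density}
  \|\chi_\Omega\,m(A)\|_{HS}^2
  =\int_\Omega\int_0^{+\infty}|m(\lambda)|^2\,dF_x(\lambda)\,d\mu(x)
\end{equation}
for bounded Borel functions $m$ with $m(0)=0$. From $F_x\leq F$ we get
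$\int w\,dF_x\leq\int w\,dF$ for every non increasing $w\geq0$. In
particular $G_x^{(k)}\leq G^{(k)}$.

\subsection{The inequality of Theorem~\ref{thm:pure}}

We use the spectral splitting of \cite{CX,Rumin09}, and keep track of the
energy $e(\lambda)=\E(\Pi_\lambda f)$ of the low frequencies. Apply
\eqref{eq:density} to $m(u)=u^{-1/2}\chi_{]\varepsilon,\lambda]}(u)$ and
let $\varepsilon\searrow0$. This gives
$\int_\Omega|\Pi_\lambda f|^2d\mu\leq e(\lambda)\int_\Omega G_x(\lambda)d\mu$
for all $\Omega$, hence
$|\Pi_\lambda f(x)|^2\leq e(\lambda)G_x(\lambda)$ almost everywhere. On
$\Omega_\lambda=\{x\mid G_x(\lambda)\leq|f(x)|^2\}$ we deduce
$|f|\leq\sqrt{e(\lambda)}\,|f|+|f-\Pi_\lambda f|$, so that
\[
  \int_{\Omega_\lambda}|f|^2d\mu\leq
  \frac{\|f-\Pi_\lambda f\|_2^2}{(1-\sqrt{e(\lambda)})^2}
  =J'(e(\lambda))\int_{]\lambda,+\infty[}\frac{de(u)}u.
\]
We integrate in $\lambda$. Since $J'$ and $e$ are increasing,
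\[
  \int_XH_x(|f|^2)\,d\mu\leq
  \int_0^{+\infty}\Bigl(\frac1u\int_0^uJ'(e(\lambda))\,d\lambda\Bigr)de(u)
  \leq\int_0^{+\infty}J'(e(u^-))\,de(u).
\]
The measure $de$ is the image of the Lebesgue measure on $]0,t[$ by
$u(v)=\min\{u\mid e(u)\geq v\}$, and $e(u(v)^-)\leq v$. So the last
integral is at most $\int_0^tJ'(v)dv=J(t)$, which is \eqref{eq:pure}.

\subsection{The dual form of $(I_k)$}
\label{sec:dual}

The following duality is in the spirit of \cite{Frank}. The convex
functions $\varphi_k$ and $S_k$ are Legendre transforms of each other:
\begin{equation}
  \label{eq:young}
  \varphi_k(r)=\sup_{0\leq t<1}\bigl(tr-S_k(t)\bigr),
\end{equation}
and for $k>0$ the supremum is attained at $t=\varphi_k'(r)$. Moreover
\begin{equation}
  \label{eq:legendre}
  \int_0^vG_x^{(k)}=\int_0^{+\infty}\varphi_k(v/\lambda)\,dF_x(\lambda),
  \qquad H_x^{(k)}(y)=\sup_{v\geq0}\Bigl(vy-\int_0^vG_x^{(k)}\Bigr).
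\end{equation}
Thus $(I_k)$ implies that, for all measurable $V\geq0$,
\begin{equation}
  \label{eq:dual}
  \int_XV\rho\,d\mu\leq\sum_iS_k(\E(f_i))
  +\int_X\int_0^{+\infty}\varphi_k\Bigl(\frac{V(x)}\lambda\Bigr)
  dF_x(\lambda)\,d\mu(x).
\end{equation}

Conversely, fix sets $X_m\nearrow X$ of finite measure. Suppose that
\eqref{eq:dual} holds for finite states and for simple functions $V$
supported in some $X_m$. Enumerate the non negative rationals
$v_0=0,v_1,\dots$, and for $x\in X_m$ let $V(x)$ maximize
$v\rho(x)-\int_0^vG_x^{(k)}$ among $v_0,\dots,v_m$. Monotone convergence
as $m\to+\infty$ gives $(I_k)$ for finite states, and then for all
states.

Given a finite state of non zero functions, we write $t_i=\E(f_i)$ and
$g_i=t_i^{-1/2}A^{1/2}f_i$. The $g_i$ are orthonormal. By
\eqref{eq:young} and Jensen's inequality, any bounded operator $K\geq0$
satisfies
\begin{equation}
  \label{eq:peierls}
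  \sum_it_i\langle Kg_i,g_i\rangle
  \leq\sum_iS_k(t_i)+\sum_i\varphi_k(\langle Kg_i,g_i\rangle)
  \leq\sum_iS_k(t_i)+\tr\varphi_k(K).
\end{equation}

\subsection{The inequality of Theorem~\ref{thm:mixed}}
\label{sec:mixed}

Let $k\geq2$. We prove \eqref{eq:dual} for a finite state and a simple
function $V$. Let $b$ be a simple Borel function with $b(0)=0$ and
$0\leq b(\lambda)\leq1/\lambda$. Write $V=\sum_pv_pP_p$ and
$B=b(A)=\sum_qb_qQ_q$, the sums being over the finitely many non zero
eigenvalues.

Choose finite rank projections $P_p^m\nearrow P_p$ and
$Q_q^m\nearrow Q_q$, and define $V_m$ and $B_m$ by the same sums.
Proposition~\ref{prop:trace} applies on the finite dimensional span of
their ranges. We have $\tr(P_p^mQ_q^m)\leq\|P_pQ_q\|_{HS}^2$, so by
\eqref{eq:density} the operator $K_m=B_m^{1/2}V_mB_m^{1/2}$ satisfies
\[
  \tr\varphi_k(K_m)\leq\sum_{p,q}\varphi_k(v_pb_q)\|P_pQ_q\|_{HS}^2
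  \leq\int_X\int_0^{+\infty}\varphi_k(V(x)/\lambda)\,dF_x(\lambda)\,d\mu.
\]
We insert this in \eqref{eq:peierls}. When $m\to+\infty$, the left side
tends to $\sum_i\|V^{1/2}B^{1/2}A^{1/2}f_i\|_2^2$ by strong convergence.
Finally let $b(\lambda)\nearrow1/\lambda$ on $]0,+\infty[$. Then
$B^{1/2}A^{1/2}f_i\to f_i$ in $L^2$, and \eqref{eq:dual} follows.

\subsection{Proof of Theorem~\ref{thm:laplace}}

We show that a Riesz mean is monotone in the coupling constant, and then
identify its limit by Weyl's law. This scheme is due to Stubbe
\cite{Stubbe}, who applied it to the moments of the eigenvalues of
Schr\"odinger operators. Here it concerns the Birman--Schwinger operator,
and the monotonicity will come from a concavity property and gauge
invariance.

Let $\alpha=n/2$, and let $V\geq0$ be bounded with compact support. For
$r>0$ and $m\geq0$, let $\cN(r,m)$ be the number of eigenvalues of
$-r\Delta-V$ strictly below $-m$, and $\cN(r)=\cN(r,0)$. By the CLR bound
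and Weyl's law \cite[Theorems XIII.12 and XIII.80]{RS},
\begin{equation}
  \label{eq:weyl}
  \sup_{r>0}r^\alpha\cN(r)<+\infty,\qquad
  \lim_{r\to0}r^\alpha\cN(r)=C_n\int_{\R^n}V^\alpha\,dx.
\end{equation}
By the min-max principle, the compact operator
$K=(-\Delta)^{-1/2}V(-\Delta)^{-1/2}$ has $\cN(r)$ eigenvalues above $r$.

\smallskip
$\bullet$ \emph{A concave functional.} Let $D=-i\nabla$. To a polynomial
$q(\xi)=|\xi-\eta|^2+c$, with $\eta\in\R^n$ and $c>0$, we associate a
bounded self-adjoint operator and the trace of its positive part:
\[
  Z_q=q(D)^{-1/2}(V+\Delta)\,q(D)^{-1/2},\qquad\tau(q)=\tr(Z_q)_+.
\]
For $r>1$, the rank of $\chi_{Z_q}(]r-1,+\infty[)$ is the maximal
dimension of a subspace of $H^1(\R^n)$ on which the form of
$V+\Delta-(r-1)q(D)$ is positive definite. Now
\[
  |\xi|^2+(r-1)q(\xi)=r\Bigl|\xi-\frac{r-1}r\eta\Bigr|^2
  +(r-1)\Bigl(c+\frac{|\eta|^2}r\Bigr),
\]
and translations in $\xi$ commute with $V$. It follows that
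\begin{equation}
  \label{eq:tau}
  \tau(q)=\int_1^{+\infty}\cN\bigl(r,(r-1)(c+|\eta|^2/r)\bigr)\,dr<+\infty.
\end{equation}

Let $(q_\theta)$ be a finite family of such polynomials, and let
$\mathbb E$ denote the average over $\theta$. Then
\begin{equation}
  \label{eq:concave}
  \mathbb E(q_\theta^{-1})\leq q^{-1}\ \text{ on }\R^n
  \quad\Longrightarrow\quad\mathbb E\,\tau(q_\theta)\leq\tau(q).
\end{equation}
Indeed $M_\theta=(q/q_\theta)^{1/2}(D)$ is bounded and
$Z_{q_\theta}=M_\theta Z_qM_\theta\leq M_\theta(Z_q)_+M_\theta$. Hence
$\tau(q_\theta)\leq\tr(M_\theta^2(Z_q)_+)$, while
$\mathbb E(M_\theta^2)\leq1$.

\smallskip
$\bullet$ \emph{Choice of the family.} Let
$\theta=(\theta_0,\theta')\in\{\pm1\}\times\{\pm1\}^n$. For small
$\varepsilon>0$ set
\[
  \beta=\frac4{1-4(n+1)\varepsilon^2},\qquad
  c_\theta=1-2\varepsilon\theta_0+(\beta-n)\varepsilon^2>0.
\]
We claim that the hypothesis of \eqref{eq:concave} holds, for any $c>0$,
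with
\[
  q(\xi)=|\xi|^2+c,\qquad
  q_\theta(\xi)=|\xi-\varepsilon\sqrt c\,\theta'|^2+c\,c_\theta.
\]
By scaling we may take $c=1$. Then $q_\theta=w-2\varepsilon\ell$, where
$w=q+\beta\varepsilon^2$ and $\ell=\theta_0+\xi\cdot\theta'$. The variable
$\ell$ is symmetric, with $\mathbb E(\ell^2)=q$ and
$\ell^2\leq(n+1)q\leq(n+1)q^2$. So
$w^2-4\varepsilon^2\ell^2\geq4q^2/\beta$, and
\[
  \mathbb E(q_\theta^{-1})=\mathbb E\,\frac w{w^2-4\varepsilon^2\ell^2}
  =\frac1w\,\mathbb E\Bigl(1+
  \frac{4\varepsilon^2\ell^2}{w^2-4\varepsilon^2\ell^2}\Bigr)
  \leq\frac1w\Bigl(1+\frac{\beta\varepsilon^2}q\Bigr)=\frac1q.
\]

\smallskip
$\bullet$ \emph{Integration over the scales.} Put
$a_\theta(r)=c_\theta+n\varepsilon^2/r$. By \eqref{eq:tau} and
\eqref{eq:concave}, for all $c>0$,
\[
  \mathbb E\int_1^{+\infty}\Bigl[\cN\bigl(r,(r-1)c\bigr)
  -\cN\bigl(r,(r-1)c\,a_\theta(r)\bigr)\Bigr]dr\geq0.
\]
For fixed $r$ and $\theta$ the bracket has a constant sign. Its integral
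against $dc/c$ is $\cN(r)\ln a_\theta(r)$, since each negative eigenvalue
of $-r\Delta-V$ contributes $\ln a_\theta(r)$. This is absolutely
integrable in $r$ by \eqref{eq:weyl}, and Fubini's theorem gives
$\int_1^{+\infty}\cN(r)\,\mathbb E(\ln a_\theta(r))\,dr\geq0$. Uniformly
in $r\geq1$,
\[
  \mathbb E(\ln a_\theta(r))
  =\tfrac12\ln\Bigl[\bigl(1+(\beta-n+n/r)\varepsilon^2\bigr)^2
  -4\varepsilon^2\Bigr]
  =(2-n+n/r)\,\varepsilon^2+O(\varepsilon^4).
\]
We divide by $2\varepsilon^2$, let $\varepsilon\to0$, and apply the result
to $V/h$ with $h>0$. This yields
\begin{equation}
  \label{eq:universal}
  \int_h^{+\infty}\Bigl(1-\alpha+\frac{\alpha h}r\Bigr)\cN(r)\,dr\geq0.
\end{equation}

\smallskip
$\bullet$ \emph{Conclusion.} Consider the $C^1$ function
\[
  W(h)=h^\alpha\tr\varphi_1(K/h)
  =h^{\alpha-1}\int_h^{+\infty}\Bigl(1-\frac hr\Bigr)\cN(r)\,dr
  =\int_1^{+\infty}\Bigl(1-\frac1r\Bigr)h^\alpha\cN(hr)\,dr.
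\]
The left side of \eqref{eq:universal} is $-h^{2-\alpha}W'(h)$. Hence
$W(1)\leq W(0^+)$, and by \eqref{eq:weyl} and dominated convergence
\[
  \tr\varphi_1(K)\leq\frac{C_n}{\alpha(\alpha-1)}\int_{\R^n}V^\alpha\,dx
  =\int_{\R^n}\int_0^{+\infty}\varphi_1(V(x)/\lambda)\,dF(\lambda)\,dx.
\]
By \eqref{eq:AL}, the inequality between the outer terms extends to
$\varphi_k$ for $k\geq1$. Then \eqref{eq:peierls} gives \eqref{eq:dual},
and $(I_k)$ follows from Section~\ref{sec:dual}, with balls for $X_m$.

\section{Optimality of the inequalities}
\label{sec:optimal}

We now prove the remaining assertions of Theorems~\ref{thm:pure}
and~\ref{thm:mixed}.

\subsection{The function $J$}

The idea is to spread the energy over many widely separated eigenvalues.
Fix $t,\theta\in\,]0,1[$ and $N\geq1$, and let $X=\{0,\dots,N-1\}$ carry
the counting measure. Set
\[
  \gamma=\sqrt{t/N},\qquad g=(\gamma,\dots,\gamma),\qquad
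  y_i=\frac\gamma{1-\theta\gamma\sqrt i}.
\]
Let $T$ be the lower triangular matrix with $T_{ii}=1$ and
$T_{ij}=\theta y_i/\sqrt i$ for $j<i$. Then
\[
  (Tg)_i=y_i\qquad\text{and}\qquad\sum_{j<i}T_{ij}^2\leq\theta^2y_i^2.
\]
Write $T=e^Y$ with $Y$ real and strictly lower triangular, and let
$\Lambda=\mathrm{diag}(R^i)$ with $R>1$. The matrix
$U=\exp(\Lambda^{-1}Y\Lambda-\Lambda Y^*\Lambda^{-1})$ is orthogonal, and
\[
  T_R=\Lambda U\Lambda^{-1}=\exp(Y-\Lambda^2Y^*\Lambda^{-2})
  \longrightarrow T\qquad\text{when }R\to+\infty.
\]

Take $A=U\Lambda^2U^*$ and $f=U\Lambda^{-1}g$. Then $\E(f)=t$ and
$R^if(i)=(T_Rg)_i\to y_i$. At the point $i$ and for $\lambda<R^{2i}$,
\[
  R^{2i}G_i(\lambda)\leq\sum_{j<i}R^{2i-2j}U_{ij}^2=\sum_{j<i}(T_R)_{ij}^2,
\]
which is less than $R^{2i}f(i)^2$ when $R$ is large. Hence
$H_i(f(i)^2)\geq R^{2i}f(i)^2$, and
\[
  \liminf_{R\to+\infty}\sum_iH_i(f(i)^2)\geq\sum_iy_i^2
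  =\frac tN\sum_{i=0}^{N-1}\bigl(1-\theta\sqrt{it/N}\bigr)^{-2}.
\]
This tends to $J(t)$ when $\theta\to1$ and $N\to+\infty$, which completes
the proof of Theorem~\ref{thm:pure}.

\subsection{The threshold $k=2$}

On $\Z/2\Z$ with the counting measure, let $A$ be the invariant operator
with eigenvalues $e^{\pm a}$. Then $F_x=F$ has two jumps of size $1/2$.
Suppose that all these operators satisfy $(I_k)$ for some $k<2$. Apply
\eqref{eq:dual} with the $g_i$ eigenvectors of $K=A^{-1/2}VA^{-1/2}$, and
optimize in the $t_i$ by \eqref{eq:young}. This gives, for $l=k$ and all
$V\geq0$,
\begin{equation}
  \label{eq:two}
  \tr\varphi_l(K)\leq\frac12\sum_x\sum_\pm\varphi_l(e^{\pm a}V(x)).
\end{equation}
By \eqref{eq:AL} this also holds for $l>k$, and we fix $l$ with
$\max(k,1)<l<2$.

Let $V$ take the values $e^{c\pm a}$ with $c>0$, and put $h=\sinh^2a$. Then
$\det K=e^{2c}$ and $\tr K=2e^c(1+h)$. So the eigenvalues of $K$ are
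$e^{c\pm s}$ with $\cosh s=1+h$, that is $s^2=2h-h^2/3+O(h^3)$. With
$\psi(u)=\varphi_l(e^u)$, the left side of \eqref{eq:two} is
\[
  \sigma(h)=\psi(c+s)+\psi(c-s)=2\psi(c)+2\psi''(c)h
  +\tfrac13\bigl(\psi^{(4)}(c)-\psi''(c)\bigr)h^2+O(h^3).
\]
Since $\cosh2a=1+2h$, the right side is $(\sigma(0)+\sigma(2h))/2$. Letting
$h\to0$, we get $\psi^{(4)}(c)\geq\psi''(c)$ for all $c>0$. But
$\psi'(u)=e^u(1-e^{-u})^l$, so $\psi''(c)>0$, while
$\psi^{(4)}(c)\sim l(l-1)(l-2)c^{l-3}$ is negative for small $c$. This
contradiction proves the second part of Theorem~\ref{thm:mixed}.

\begin{rem}
  The function $\psi(u)=\varphi_2(e^u)=2(\sinh u-u)_+$ solves
  $\psi^{(4)}-\psi''=2\delta_0$. It is thus extremal for the necessary
  condition just found.
\end{rem}

\subsection{The Orlicz function $H^{(k)}$}

If $A=a(D)$ on $\R^n$, then
$F(\lambda)=(2\pi)^{-n}\mathrm{vol}\{0<a\leq\lambda\}$. Any $F$ is obtained
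on $\R$ by taking $a(\xi)=\inf\{\lambda\mid 2\pi F(\lambda)\geq\xi\}$ for
$0<\xi<2\pi F(+\infty)$, and $a=0$ elsewhere.

We test the inequality on semiclassical states, similar to those of
\cite[\S2]{Rumin11}. Fix $s>0$. Let $m(\lambda)=\varphi_k'(s/\lambda)$ for
$\lambda>0$ and $m(0)=0$, so that $0\leq m<1$. For $\Omega=\,]0,R[^n$, the
operator $\chi_\Omega m(A)\chi_\Omega$ has finite trace. Let $(e_i)$ be a
Hilbert basis of $L^2(\Omega)$ made of its eigenvectors. The eigenvalues
$t_i=\langle m(A)e_i,e_i\rangle$ are less than $1$.

The multiplier $A^{-1/2}m(A)^{1/2}$ is the convolution by a function $h$
with $\|h\|_2^2=G^{(k)}(s)$. Since $e_i\in L^1$, the functions $f_i=h*e_i$
are in $L^2$. They form a state, with
\[
  \E(f_i)=t_i\qquad\text{and}\qquad\rho(x)=\int_\Omega|h(x-y)|^2\,dy.
\]
By Jensen's inequality, \eqref{eq:density}, the equality case in
\eqref{eq:young}, and \eqref{eq:legendre},
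\[
  R^{-n}\sum_iS_k(t_i)\leq\int_0^{+\infty}S_k(m(\lambda))\,dF(\lambda)
  =sG^{(k)}(s)-\int_0^sG^{(k)}=H^{(k)}(G^{(k)}(s)).
\]
When $R\to+\infty$, one has $\rho(Rx)\to G^{(k)}(s)$ for $x\in\,]0,1[^n$. If
$\widetilde H$ is as in Theorem~\ref{thm:mixed}, Fatou's lemma gives
$\widetilde H(y)\leq H^{(k)}(y)$ at $y=G^{(k)}(s)$.

For $k>0$ the function $G^{(k)}$ is continuous, and goes from $0$ to
$G(+\infty)$. By lower semicontinuity, $\widetilde H\leq H^{(k)}$ on the
closure of its range. Beyond $G(+\infty)$ the function $H^{(k)}$ is
infinite. This ends the proof of Theorem~\ref{thm:mixed}.

\section{Polynomial and heat decays}
\label{sec:decays}

\subsection{Proof of Corollary~\ref{cor:poly}}

Let $k=2$, or $k=1$ for the Laplacian, and $\kappa=\kappa_k(\alpha)$. Since
$\varphi_k(v/\lambda)$ decreases with $\lambda$,
\[
  \int_0^{+\infty}\varphi_k(v/\lambda)\,dF_x(\lambda)
  \leq Cv^\alpha\int_1^{+\infty}\varphi_k'(r)\,r^{-\alpha}\,dr
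  =C\,\mathrm B(\alpha-1,k+1)\,v^\alpha.
\]
Let $r$ realize the minimum in $\kappa_k(\alpha)$, and $t=\varphi_k'(r)$.
Take a state with all $\E(f_i)\leq1$ and finite total energy
$E=\sum_i\E(f_i)$. By convexity,
$\sum_iS_k(t\E(f_i))\leq ES_k(t)=E(rt-\varphi_k(r))$. Then
\eqref{eq:dual}, applied to $(\sqrt t f_i)$ and $rV$, gives
\[
  rt\Bigl(\int_XV\rho\,d\mu-E\Bigr)
  \leq\varphi_k(r)\Bigl(\kappa C\int_XV^\alpha\,d\mu-E\Bigr).
\]
So $\int V\rho\leq E$ as soon as $\kappa C\int V^\alpha\leq E$, which is
\eqref{eq:sobolev} by duality. For \eqref{eq:clr}, we take as in
\cite{Frank} a basis of the subspace that is orthonormal for $\E$. Then
$E=N$ and the left side is positive, hence so is the right side.

The last two lines of the table in Section~\ref{sec:intro} come from the
test values $r=10.5$, $5.1$, $3.5$, $2.8$ for $\kappa_2$, and $r=6.7$,
$3.5$, $2.6$, $2.15$ for $\kappa_1$. When $\alpha\to+\infty$, the choice
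$r=1+(k+1)/\alpha$ gives the limits $2e^3/9$ and $e^2/2$.

\subsection{The heat version}

The analogue of \cite[Theorem~1.2]{Rumin09} corresponds to $k=\infty$. Let
$\Pi$ be the projection on $(\ker A)^\bot$.

\begin{prop}
  Suppose that $M(t)=\int_t^{+\infty}\|e^{-sA}\Pi\|_{1,\infty}\,ds$ is
  finite for $t>0$. Then every state with all $\E(f_i)<1$ satisfies
  \[
    \int_X\int_0^{+\infty}\bigl(\rho(x)-M(t)\bigr)_+\,\frac{dt}{t^2}\,d\mu
    \leq\sum_i\int_0^{\E(f_i)}\frac{du}{|\ln u|}.
  \]
\end{prop}

\begin{proof}
  From $e^{-v}=\frac12\int_0^{+\infty}(u-v)_+^2e^{-u}du$ we get
  \[
    \varphi_\infty(r):=\int_0^re^{-1/s}\,ds
    =\frac12\int_0^{+\infty}\varphi_2(ur)\,ue^{-u}\,du.
  \]
  So \eqref{eq:trace} holds for the convex increasing function
  $\varphi_\infty$, whose Legendre transform is $\int_0^tdu/|\ln u|$.
  Sections~\ref{sec:dual} and~\ref{sec:mixed} apply unchanged, with
  \[
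    G_x^{(\infty)}(\lambda)=\int_0^{+\infty}e^{-u/\lambda}\,\frac{dF_x(u)}u
    =\int_{1/\lambda}^{+\infty}\int_0^{+\infty}e^{-su}\,dF_x(u)\,ds
    \leq M(1/\lambda).
  \]
  It remains to set $t=1/\lambda$.
\end{proof}

The dual inequality for $\varphi_\infty$ is the trace bound behind Lieb's
constant \cite{Lieb}. Rozenblum and Solomyak \cite{RoS} extended it to
semigroups dominated by a positivity preserving one. The proof above needs
no such hypothesis.

\begin{thebibliography}{99}

\bibitem{AL}
M.~Aizenman and E.~H. Lieb.
On semi-classical bounds for eigenvalues of Schr\"odinger operators.
{\em Phys. Lett. A}, 66:427--429, 1978.

\bibitem{CR}
T.~Carvalho~Corso and T.~Ried.
On a variational problem related to the Cwikel--Lieb--Rozenblum and
Lieb--Thirring inequalities. arXiv:2403.04347.

\bibitem{CX}
J.-Y. Chemin and C.-J. Xu.
Inclusions de Sobolev en calcul de Weyl--H\"ormander et champs de vecteurs
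sous-elliptiques.
{\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 30:719--751, 1997.

\bibitem{Frank}
R.~L. Frank.
Cwikel's theorem and the CLR inequality.
{\em J. Spectr. Theory}, 4:1--21, 2014.

\bibitem{Heinavaara}
O.~Hein\"avaara.
Convolution comparison measures. arXiv:2602.10373.

\bibitem{HKRV}
D.~Hundertmark, P.~Kunstmann, T.~Ried, and S.~Vugalter.
Cwikel's bound reloaded.
{\em Invent. Math.}, 231:111--167, 2023.

\bibitem{KM}
R.~Kumar and R.~Meka.
A non-commutative binomial theorem, extensions, and applications.
arXiv:2611.33774.

\bibitem{Lieb}
E.~H. Lieb.
Bounds on the eigenvalues of the Laplace and Schroedinger operators.
{\em Bull. Amer. Math. Soc.}, 82:751--753, 1976.

\bibitem{LT}
E.~H. Lieb and W.~Thirring.
Inequalities for the moments of the eigenvalues of the Schr\"odinger
Hamiltonian and their relation to Sobolev inequalities.
In {\em Studies in Mathematical Physics}, pages 269--303. Princeton
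University Press, 1976.

\bibitem{RS}
M.~Reed and B.~Simon.
{\em Methods of Modern Mathematical Physics IV. Analysis of Operators}.
Academic Press, 1978.

\bibitem{RoS}
G.~Rozenblum and M.~Solomyak.
CLR-estimate for the generators of positivity preserving and positively
dominated semigroups.
{\em St. Petersburg Math. J.}, 9:1195--1211, 1998.

\bibitem{Rumin09}
M.~Rumin.
Around a Sobolev--Orlicz inequality for operators of given spectral density.
arXiv:0902.2690.

\bibitem{Rumin10}
M.~Rumin.
Spectral density and Sobolev inequalities for pure and mixed states.
{\em Geom. Funct. Anal.}, 20:817--844, 2010.

\bibitem{Rumin11}
M.~Rumin.
Balanced distribution-energy inequalities and related entropy bounds.
{\em Duke Math. J.}, 160:567--597, 2011.

\bibitem{Stubbe}
J.~Stubbe.
Universal monotonicity of eigenvalue moments and sharp Lieb--Thirring
inequalities.
{\em J. Eur. Math. Soc.}, 12:1347--1353, 2010.

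\end{thebibliography}

\end{document}
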